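\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{thm}

\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sO}{\mathscr O}
\newcommand{\sL}{\mathscr L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}

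\title[Resolutions that do not lift]{Resolutions of globally $F$-regular varieties
need not lift to characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Frobenius split varieties are expected to be much closer to characteristic zero than
arbitrary varieties in characteristic $p>0$. They always lift modulo $p^2$
\cite{Zda18}, and a folklore conjecture predicts that the normal projective ones lift to
the Witt vectors (cf.\ \cite[\S1.7]{AZ21}, \cite[Conjecture 1.2]{BBKW24}). In order to
apply results from characteristic zero to a singular variety, one usually needs to lift
a resolution. For surfaces this was achieved by Bernasconi, Brivio, Kawakami and
Witaszek, and it is how they proved the conjecture in dimension two.

\begin{thm}[{\cite[Theorem 1.3]{BBKW24}}]\label{t-surf}
  Let $X$ be a globally $F$-split normal projective surface over an algebraically closed
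  field $k$ of characteristic $p>0$. Then some log resolution $Y\to X$ lifts to $W(k)$,
  together with its exceptional divisor.
\end{thm}

Earlier, Cascini, Tanaka and Witaszek had shown that in large characteristic a klt del
Pezzo surface is globally $F$-regular or has a log resolution that lifts to
characteristic zero \cite[Theorem 1.1]{CTW17}. These theorems raise the question whether
liftable resolutions exist under the same hypotheses in higher dimension. We answer it
in the negative, in every characteristic. The obstruction survives if one forgets the
exceptional divisor, allows ramified liftings, or replaces resolutions by alterations.

\begin{notation}\label{not:lift}
  Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and $R$ is a
  complete discrete valuation ring of characteristic $0$ with uniformizer $\pi$ and
  residue field $k$. A \emph{lifting} of a projective $k$-scheme $V$ over $R$ is a flat
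  projective $R$-scheme with closed fiber $V$. A \emph{formal lifting} is a compatible
  system of flat $R/\pi^m$-schemes $V_m$ with $V_1=V$. A lifting of a morphism is an
  extension of it to some liftings of its source and target. An object \emph{lifts to
  characteristic zero} if it lifts over some $R$. A \emph{resolution} of a projective
  variety is a birational morphism to it from a smooth projective variety.
\end{notation}

\begin{thm}\label{t-main}
  Over every $k$ there exists a $\Q$-factorial globally $F$-regular Fano fourfold $X$ of
  Picard number one with the following properties.
  \begin{enumerate}
  \item If $Y\to X$ is any resolution, then $Y$ does not lift to characteristic zero,
    even formally.
  \item No surjective morphism $Y\to X$ from a smooth projective variety lifts to
    characteristic zero.
  \end{enumerate}
\end{thm}

\begin{cor}\label{c-main}
  Over every $k$ there exist
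  \begin{itemize}
  \item globally $F$-regular Fano varieties of every dimension $n\geq 4$, and
  \item klt Fano varieties of every dimension $n\geq 6$ that are not globally $F$-split,
  \end{itemize}
  none of whose resolutions lifts to characteristic zero, even formally.
\end{cor}

The fourfold is a weighted hypersurface $uv=f$, where $f$ defines a general projection
to $\P^3$ of a non-liftable surface $S$. The term $uv$ makes $X$ globally $F$-regular
whatever the surface is. Along the double curve of the projection, $X$ has threefold
nodes. We show that a lifting of $X$ dominated by a smooth $R$-scheme cannot smooth these
nodes, and that a lifting which keeps them produces a lifting of $S$.

\begin{rmk}
  The variety $X$ itself lifts to $W(k)$, so \eqref{t-main} does not disprove the
  folklore conjecture. It shows that in dimension at least four the conjecture cannot be
  proved by lifting a resolution. We do not know whether \eqref{t-main} has an analogue
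  in dimension three.
\end{rmk}

\begin{rmk}
  Nodes were used to obstruct liftings of \emph{small} resolutions by Cynk and van
  Straten \cite{CvS09}, and by Liedtke and Satriano \cite[Theorem 2.6]{LS14}, who found
  liftable nodal threefolds with non-liftable small resolutions. The contrast between a
  non-liftable variety and a birational hypersurface model also appears in \cite{LS14}.
  Van Dobben de Bruyn \cite{vDdB21} constructed a smooth projective variety that is not
  dominated by any smooth liftable variety. In contrast, our $X$ is rational, so the
  obstruction is not an invariant of the function field.
\end{rmk}

\section{Preliminaries}

A normal projective variety is \emph{globally $F$-regular} if the section ring of an
ample line bundle on it is strongly $F$-regular \cite{Smi00}. Such a variety is globally
$F$-split, and it is klt if it is $\Q$-Gorenstein \cite[Theorem 3.3]{HW02}.

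We use the following case of Glassbrenner's criterion \cite{Gla96}. Let $B$ be a domain
which is the quotient of a positively graded polynomial ring over $k$, with irrelevant
ideal $\mathfrak m$, by a homogeneous polynomial $h$. Suppose that $c$ is homogeneous and
nonzero in $B$, that $B[c^{-1}]$ is regular, and that $c\,h^{q-1}\notin\mathfrak m^{[q]}$
for some power $q>1$ of $p$. Then $B$ is strongly $F$-regular.

We also need four known results.

\begin{thm}[{Chatzistamatiou--R\"ulling \cite[Theorem 1]{CR11}}]\label{t-CR}
  Let $g:Y\to X$ and $g':Y'\to X$ be proper morphisms of $k$-varieties, with $Y$ and $Y'$
  smooth and birational over $X$. Then $R^ig_*\sO_Y\simeq R^ig'_*\sO_{Y'}$ for all $i$.
\end{thm}

\begin{lem}[{\cite{CvS09}, cf.\ \cite[\S2.4]{BBKW24}}]\label{l-down}
  Let $g:Y\to X$ be a morphism of projective $k$-varieties with $g_*\sO_Y=\sO_X$ and
  $R^1g_*\sO_Y=0$. If $(Y_m)$ is a formal lifting of $Y$ over $R$, then the sheaves
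  $g_*\sO_{Y_m}$ define a formal lifting $(X_m)$ of $X$, and $g$ extends to compatible
  morphisms $Y_m\to X_m$.
\end{lem}

\begin{thm}[{Gabber, see \cite[Theorem 1.1.2]{CS24}}]\label{t-purity}
  Let $(A,\mathfrak m)$ be a Noetherian local complete intersection and $\ell$ a prime
  invertible in $A$. Then $H^i_{\mathfrak m}(A,\mu_\ell)=0$ for $i<\dim A$.
\end{thm}

\begin{thm}[{Vakil \cite[Main Theorem 1.1]{Vak06}}]\label{t-vakil}
  Over every $k$ there is a smooth projective surface whose versal deformation ring is
  annihilated by $p$. In particular, it does not lift to characteristic zero.
\end{thm}

Cohomology with finite coefficients is always \'etale cohomology. The next three lemmas
are standard, and we include their proofs.

\begin{lem}\label{l-trace}
  Let $g:\cV\to\cW$ be a proper surjective morphism of integral smooth quasi-projective
  $R$-schemes of the same relative dimension. Let $e$ be its degree and $\ell$ a prime
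  not dividing $pe$. Then $\mu_\ell\to\mathbf Rg_*\mu_\ell$ has a left inverse in the
  derived category of \'etale sheaves on $\cW$.
\end{lem}

\begin{proof}
  Poincar\'e duality for $\cV$ and $\cW$ over $R$ \cite[XVIII, 3.2.5]{SGA4} gives
  $g^!\mu_\ell\simeq\mu_\ell$, and hence a trace map $\mathbf Rg_*\mu_\ell\to\mu_\ell$.
  As $\cW$ is connected, the composite $\mu_\ell\to\mathbf Rg_*\mu_\ell\to\mu_\ell$ is
  multiplication by a constant. Over a dense open subset of the generic fiber $g$ is
  finite \'etale, so the constant is $e$.
\end{proof}

\begin{lem}\label{l-rank2}
  Let $Q$ be a regular local ring of dimension $3$, and $Q\subseteq C$ a finite extension
  of rank at most $2$ with $C$ a normal domain. Then $C$ is free over $Q$.
\end{lem}

\begin{proof}
  If the rank is $1$, then $C=Q$, so assume that it is $2$. The $Q$-module $C$ is
  reflexive, hence free at every prime of height at most $2$. The element $1$ is nonzero
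  in every fiber of $C$, so $C/Q$ is free at these primes as well. At the maximal ideal,
  $$
  \operatorname{depth}C/Q\geq\min\{\operatorname{depth}C,\ \operatorname{depth}Q-1\}\geq2.
  $$
  Thus $C/Q$ is reflexive of rank one. It is free because $Q$ is factorial, and therefore
  $C$ is free.
\end{proof}

We call a closed point $z$ of a surface $Z$ a \emph{crossing point} if
$\widehat\sO_{Z,z}\simeq k[[s,t,r]]/(st)$. The following is a weak form of the theorem on
generic projections (cf.\ \cite{Rob71}). It holds in every characteristic, including $2$.

\begin{lem}\label{l-proj}
  Let $S$ be a smooth projective surface over $k$. There is a finite morphism
  $\nu:S\to\P^3$, birational onto a surface $Z$ of degree $d\geq 3$, such that
  \begin{enumerate}
  \item all but finitely many singular points of $Z$ are crossing points, and
  \item for every closed point $w\in S$, the local ring at $w$ of the fiber
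    $\nu^{-1}(\nu(w))$ has length at most $2$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Let $L$ be the fifth power of a very ample line bundle. Then $H^0(S,L)\to H^0(W,L|_W)$
  is surjective for every subscheme $W\subset S$ of length at most $6$. Let $\nu$ be given
  by a general element of $H^0(S,L)^{\oplus4}$. It is a morphism, and it is finite because
  $L$ is ample.

  By the surjectivity, a condition on $\nu|_W$ has the same codimension in
  $H^0(S,L)^{\oplus 4}$ as in the space of all maps $W\to\P^3$. The table lists these
  codimensions, together with the dimension of the family of points or subschemes at
  which each condition can be imposed. The points $w,w',w''$ are distinct.
  \begin{center}\small
  \begin{tabular}{p{8.2cm}cc}
    condition & codim. & family\\ \hline
    $d\nu_w$ is not injective & $2$ & $2$\\
    $d\nu_w=0$ & $6$ & $2$\\
    $\nu$ is constant on a connected curvilinear subscheme of length $3$ & $6$ & $4$\\
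    $\nu(w)=\nu(w')$ & $3$ & $4$\\
    $\nu(w)=\nu(w')$, and $d\nu_w$, $d\nu_{w'}$ are injective with the same image
      & $5$ & $4$\\
    $\nu(w)=\nu(w')=\nu(w'')$ & $6$ & $6$
  \end{tabular}
  \end{center}
  For general $\nu$ the second, third and fifth conditions never occur, the first and
  last occur finitely often, and the fourth occurs in dimension at most one.

  The second and third rows give (2). By the first and fourth rows $\nu$ is birational
  onto its image $Z$, which therefore has degree $L^2\geq25$. Outside a finite set, a
  point of $Z$ has at most two preimages, $\nu$ is unramified at them, and two branches
  have distinct tangent planes. This gives (1).
\end{proof}

\section{Examples}

\begin{ex}\label{ex-main}
  Let $S$ be a smooth projective surface over $k$, let $\nu:S\to Z\subset\P^3$ be as in
  \eqref{l-proj}, and let $f\in k[x_0,\dots,x_3]$ be the irreducible form of degree $d$
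  that defines $Z$. Set
  $$
  B=k[x_0,\dots,x_3,u,v]/(uv-f),\qquad \deg x_i=\deg u=1,\quad\deg v=d-1,
  $$
  and $X=\Proj B$. Let $P\in X$ be the point where only $v$ is nonzero, and put
  $X^\circ=X\setminus\{P\}$.

  The chart $D_+(x_i)$ is the hypersurface $uv=f|_{x_i=1}$ in $\A^5$, and
  $D_+(u)\simeq\A^4$. These charts cover $X^\circ$, so $\sO_X(1)$ is invertible on
  $X^\circ$, with $j$-th power $\sO_X(j)$. Since $B[v^{-1}]=k[x_0,\dots,x_3,v^{\pm1}]$, the
  chart $D_+(v)$ is the spectrum of the $(d-1)$-st Veronese subring of
  $k[x_0,\dots,x_3]$, and every $\sO_X(j)$ has depth $4$ at its vertex $P$.

  We identify $Z$ with $(u=v=0)\subset X$. Then the singular locus of $X$ is
  $\{P\}\cup\operatorname{Sing}Z$. In particular $X$ is normal, and it is a rational
  variety.

  The ring $B$ is Cohen--Macaulay of dimension $5$ with $a$-invariant $-4$. Hence
  $H^0(X,\sO_X(j))=B_j$ and $H^i(X,\sO_X(j))=0$ for $0<i<4$ and all $j$, and also
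  \begin{equation}\label{eq-O}
    H^i(X,\sO_X)=0\qquad\text{for all } i>0.
  \end{equation}
  By the depth at $P$, removing $P$ does not change cohomology in degrees at most $2$.
  So for all $j$,
  \begin{equation}\label{eq-punct}
    H^0(X^\circ,\sO_X(j))=B_j,\qquad
    H^1(X^\circ,\sO_X(j))=H^2(X^\circ,\sO_X(j))=0 .
  \end{equation}
\end{ex}

We keep this notation for the rest of the paper.

\begin{prop}\label{p-fano}
  $X$ is a $\Q$-factorial globally $F$-regular Fano fourfold of Picard number one.
\end{prop}

\begin{proof}
  The divisor $H=(u=0)$ is integral because $f$ is irreducible, and its complement is
  $\A^4$. So $H$ generates the class group. A positive multiple of $H$ is an ample Cartier
  divisor, hence $X$ is $\Q$-factorial of Picard number one.

  On $D_+(x_0)$ the canonical sheaf is generated by
  $u^{-1}du\wedge dx_1\wedge dx_2\wedge dx_3$. The standard volume form of
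  $D_+(u)\simeq\A^4$ is $\pm u^{-4}$ times this generator. Thus $K_X\sim-4H$ and $X$ is
  Fano.

  The ring $B[u^{-1}]$ is regular. Let $q>d$ be a power of $p$, and regard
  $u(uv-f)^{q-1}$ as a polynomial in $u$ and $v$. The coefficient of $u^{q-1}v^{q-2}$ is
  $-(q-1)f=f$, which does not lie in $(x_0^q,\dots,x_3^q)$. By Glassbrenner's criterion
  $B$ is strongly $F$-regular. The section ring of the ample line bundle $\sO_X(d-1)$ is a
  direct summand of $B$, so it is strongly $F$-regular too.
\end{proof}

\begin{prop}\label{p-rat}
  For every resolution $g:Y\to X$ we have $\mathbf Rg_*\sO_Y\simeq\sO_X$.
\end{prop}

\begin{proof}
  In an \'etale neighborhood of a crossing point of $Z$ we can write $f=st$, where $s,t$
  are part of a system of coordinates. Thus outside a finite set, $X$ is smooth or
  \'etale locally isomorphic to $(uv=st)\times\A^1$. The blow-up of the ideal $(u,s)$
  resolves the latter variety, and its structure sheaf has no higher direct images. By
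  \eqref{t-CR}, the cone $N$ of $\sO_X\to\mathbf Rg_*\sO_Y$ has finite support.

  Since $Y$ is rational, \eqref{t-CR} also gives $H^i(Y,\sO_Y)=0$ for $i>0$. Together with
  \eqref{eq-O}, this shows that the hypercohomology of $N$ vanishes. A complex with finite
  support and no hypercohomology is zero.
\end{proof}

\begin{prop}\label{p-lifts}
  Every formal lifting of $X$ over $R$ is the completion of
  $$
  \cX_F=\Proj R[x_0,\dots,x_3,u,v]/(uv-F)
  $$
  for some form $F\in R[x_0,\dots,x_3]$ of degree $d$ that reduces to $f$. Every lifting
  of $X$ over $R$ is isomorphic to some $\cX_F$.
\end{prop}

\begin{proof}
  Let $(X_m)$ be a formal lifting, and $X_m^\circ\subset X_m$ the complement of $P$.
  Because $H^2(X^\circ,\sO_X)=0$, the line bundle $\sO_X(1)|_{X^\circ}$ lifts to
  compatible line bundles $\sL_m$ on $X_m^\circ$. Put
  $$
  \widetilde B=\bigoplus_{j\geq0}\varprojlim_m H^0(X_m^\circ,\sL_m^{\otimes j}).
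  $$
  By \eqref{eq-punct}, each graded piece of $\widetilde B$ is a finite free $R$-module and
  $\widetilde B/\pi\widetilde B=B$. Lift the generators of $B$ and apply Nakayama's lemma
  in each degree. This gives $\widetilde B\simeq R[x,u,v]/(G)$, where $G$ is homogeneous
  of degree $d$ and reduces to $uv-f$.

  Let $\cX=\Proj\widetilde B$. The natural morphism $X_m^\circ\to\cX\otimes R/\pi^m$ is an
  isomorphism onto the complement of $P$, since this holds modulo $\pi$ and both schemes
  are flat. Both $X_m$ and $\cX\otimes R/\pi^m$ have depth at least $2$ at $P$, so their
  structure sheaves are pushed forward from the complement of $P$. Hence the isomorphisms
  extend over $P$, compatibly in $m$.

  As $2(d-1)>d$, we have $G=v\,\lambda(x,u)+G'(x,u)$, where $\lambda$ is a linear form
  congruent to $u$ modulo $\pi$. Take $\lambda$ as the new variable $u$, write
  $G'=u\,G''(x,u)-F(x)$, and take $v+G''$ as the new variable $v$. These changes are
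  trivial modulo $\pi$, and they turn $G$ into $uv-F$. The last assertion follows from
  Grothendieck's existence theorem \cite[5.4.1]{EGAIII}.
\end{proof}

\begin{cor}\label{c-morph}
  Let $g:Y\to X$ be a morphism from a smooth projective variety with
  $\mathbf Rg_*\sO_Y\simeq\sO_X$. If $Y$ has a formal lifting over $R$, then $g$ has a
  lifting over $R$.
\end{cor}

\begin{proof}
  By \eqref{l-down} and \eqref{p-lifts}, $g$ extends to a morphism from the formal lifting
  of $Y$ to the completion of some $\cX_F$. By \eqref{eq-O} we have $H^2(Y,\sO_Y)=0$, so
  an ample line bundle on $Y$ lifts to all orders. The formal lifting of $Y$ and the
  morphism are therefore algebraizable \cite[5.4.5, 5.4.1]{EGAIII}.
\end{proof}

\section{Main result}

\begin{prop}\label{p-nodes}
  Let $Y\to X$ be a surjective morphism from a smooth projective variety, and suppose that
  it lifts to $g:\cY\to\cX=\cX_F$. Let $\cZ=(F=0)\subset\P^3_R$. Then at every crossing
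  point $z$ of $Z$ there is an isomorphism of $R$-algebras
  $$
  \widehat\sO_{\cZ,z}\simeq R[[s,t,r]]/(st).
  $$
\end{prop}

\begin{proof}
  The scheme $\cY$ is smooth over $R$. Embed it in a projective space over $R$. If
  $\dim Y>4$, then a general hyperplane section of $Y$ is smooth and connected, and it
  meets every fiber of $Y\to X$. Any lifting of the hyperplane cuts out a smooth
  $R$-subscheme of $\cY$. So we may assume that $\dim Y=4$. The image of $g$ is closed and
  irreducible and strictly contains $X$, so it is all of the integral scheme $\cX$. Thus
  $g$ is generically finite, say of degree $e$. Fix a prime $\ell\nmid pe$.

  Write $\widehat\sO_{Z,z}\simeq k[[s,t,r]]/(st)$ and lift $r$. Then
  $\widehat\sO_{\cZ,z}$ is a flat deformation over $R[[r]]$ of the node $k[[s,t]]/(st)$.
  By the description of the versal deformation of a node \cite[2.23]{dJ96},
  $$
  \widehat\sO_{\cZ,z}\simeq R[[s,t,r]]/(st-c)\qquad\text{for some } c\in R[[r]].
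  $$
  We suppose that $c\neq0$ and derive a contradiction.

  Let $\cN\subset\cZ$ be the locus where $\cZ$ is not smooth over $R$. In the completion
  at $z$ it is contained in $(s=t=0)=\Spec R[[r]]/(c)$, which has dimension one. Hence the
  singular curve of $Z$ through $z$ is an irreducible component of $\cN$. Let $\xi$ be its
  generic point.

  Identify $\cZ$ with $(u=v=0)\subset\cX$. By the Jacobian criterion, $\cN$ is also the
  non-smooth locus of $\cX$ over $R$ on the charts $D_+(x_i)$. Let $A$ be the strict
  henselization of $\sO_{\cX,\xi}$. It is a hypersurface ring of dimension $4$, and its
  punctured spectrum $\cU$ maps to the smooth locus $\cX^{\rm sm}$ of $\cX$ over $R$. By
  \eqref{t-purity},
  \begin{equation}\label{eq-zero}
    H^2(\cU,\mu_\ell)\simeq H^3_{\mathfrak m}(A,\mu_\ell)=0 .
  \end{equation}

  Let $A_0=A/\pi A$, and let $U\subset\cU$ be its punctured spectrum. Since $f=st$ in an
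  \'etale neighborhood of $z$, the ring $A_0$ is a threefold node: its maximal ideal is
  $(u,v,s,t)$, with the relation $uv=st$. The blow-up $X'\to\Spec A_0$ of $(u,s)$ is
  regular, and it is an isomorphism over $U$. Its closed fiber is a projective line, of
  codimension $2$. So $\Pic U=\Pic X'$. The tautological line bundle of the blow-up has
  degree $1$ on this line, hence its restriction $M$ to $U$ is not divisible by $\ell$ in
  $\Pic U$. By the Kummer sequence,
  \begin{equation}\label{eq-nonzero}
    \gamma=c_1(M)\neq0\qquad\text{in } H^2(U,\mu_\ell).
  \end{equation}

  We now use $g$ to extend $\gamma$ to $\cU$. Let $\cY_A$, $Y_{A_0}$, $\cV$ and $V$ be the
  base changes of $g:\cY\to\cX$ to $\Spec A$, $\Spec A_0$, $\cU$ and $U$. The scheme
  $Y_{A_0}$ is Noetherian and is a limit of \'etale $Y$-schemes, so it is regular. Thus
  $g^*M$ extends from the open subset $V$ to a line bundle on $Y_{A_0}$. Let
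  $\beta\in H^2(Y_{A_0},\mu_\ell)$ be its Chern class. By proper base change over the
  henselian rings $A$ and $A_0$, the restriction map
  $$
  H^2(\cY_A,\mu_\ell)\to H^2(Y_{A_0},\mu_\ell)
  $$
  is an isomorphism, as both groups restrict isomorphically to the cohomology of the
  common closed fiber. Let $\widetilde\beta$ be the preimage of $\beta$.

  By \eqref{l-trace}, the map $\mu_\ell\to\mathbf Rg_*\mu_\ell$ has a left inverse over
  $\cX^{\rm sm}$. Pull it back to $\cU$ and to $U$. Using proper base change again, we
  obtain maps
  $$
  \rho:H^2(\cV,\mu_\ell)\to H^2(\cU,\mu_\ell),\qquad
  \rho_0:H^2(V,\mu_\ell)\to H^2(U,\mu_\ell)
  $$
  that commute with restriction and satisfy $\rho_0\circ g^*={\rm id}$. Therefore
  $$
  \rho(\widetilde\beta|_{\cV})|_U=\rho_0(\beta|_V)=\rho_0(g^*\gamma)=\gamma .
  $$
  The left side vanishes by \eqref{eq-zero}, which contradicts \eqref{eq-nonzero}. Hence
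  $c=0$.
\end{proof}

\begin{prop}\label{p-norm}
  Let $\cZ=(F=0)\subset\P^3_R$ be a lifting of $Z$ such that
  $\widehat\sO_{\cZ,z}\simeq R[[s,t,r]]/(st)$ at every crossing point $z$ of $Z$. Then the
  normalization $\cS$ of $\cZ$ is a lifting of $S$ over $R$.
\end{prop}

\begin{proof}
  The scheme $\cZ$ is integral and excellent. So $\cS$ is finite over $\cZ$, and it is flat
  and projective over $R$. Its closed fiber $S_0$ is a Cartier divisor on a normal scheme,
  hence has pure dimension $2$ and no embedded points. We must show that $S_0\simeq S$.

  Normalization commutes with completion. Thus, over the smooth points and the crossing
  points of $Z$, the morphism $S_0\to Z$ is the normalization of $Z$. By
  \eqref{l-proj}(1) only finitely many points of $Z$ are left. It follows that $S_0$ is
  integral, that its normalization is $S$, and that $S\to S_0$ is an isomorphism outside a
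  finite set. It remains to prove that $S_0$ is normal at each closed point $y$.

  Let $C=\widehat\sO_{\cS,y}$, a complete normal local domain of dimension $3$. By
  Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2}, the punctured spectrum of
  $C/\pi C$ is connected. It is also the disjoint union of the punctured spectra of the
  rings $\widehat\sO_{S,w}$, where $w$ runs over the preimages of $y$. So there is only one
  such $w$, and $C/\pi C\subseteq\widehat\sO_{S,w}$ is a finite birational extension of
  domains.

  Take three affine coordinates of $\P^3$ centered at $\nu(w)$. By \eqref{l-proj}(2), they
  generate an ideal of colength at most $2$ in $\widehat\sO_{S,w}$. Such an ideal needs
  only two generators, so by Nakayama's lemma it is generated by two of the coordinates,
  say $a$ and $b$. Then $\widehat\sO_{S,w}$ is finite free of rank at most $2$ over
  $k[[a,b]]$. Its subring $C/\pi C$ contains $k[[a,b]]$ and is finite over it of the same
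  rank.

  Lift $a$ and $b$ to $C$. Since $C$ is complete, it is finite over $Q=R[[a,b]]$, and
  $Q\to C$ is injective for dimension reasons. As $C$ is torsion free over $Q$, it is free
  at the height one prime $\pi Q$. So its rank equals the rank of $C/\pi C$ over
  $k[[a,b]]$, which is at most $2$. By \eqref{l-rank2}, $C$ is free over $Q$. Hence
  $C/\pi C$ is Cohen--Macaulay. It is also regular in codimension one, so it is normal.
\end{proof}

\begin{thm}\label{t-S}
  Let $S$ be a smooth projective surface over $k$ and let $X$ be as in \eqref{ex-main}.
  Let $g:Y\to X$ be a surjective morphism from a smooth projective variety. Assume that
  \begin{itemize}
  \item $g$ lifts over $R$, or
  \item $\mathbf Rg_*\sO_Y\simeq\sO_X$ and $Y$ has a formal lifting over $R$.
  \end{itemize}
  Then $S$ lifts over $R$.
\end{thm}

\begin{proof}
  The second assumption implies the first by \eqref{c-morph}. The target of a lifting of
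  $g$ is some $\cX_F$ by \eqref{p-lifts}. Now apply \eqref{p-nodes} and \eqref{p-norm}.
\end{proof}

\begin{proof}[Proof of \eqref{t-main}]
  Take $S$ as in \eqref{t-vakil}, and combine \eqref{p-fano}, \eqref{p-rat} and
  \eqref{t-S}.
\end{proof}

\begin{proof}[Proof of \eqref{c-main}]
  Let $S$ and $X$ be as in the preceding proof. Let $T$ be a rational projective variety
  that has a resolution $T'$, let $Y\to X\times T$ be a resolution, and let $g:Y\to X$ be
  the induced morphism. We claim that $Y$ has no formal lifting to characteristic zero.

  By \eqref{t-CR}, $H^i(T',\sO_{T'})=0$ for $i>0$. Work \'etale locally on $X$, away from a
  finite set, and compare $Y$ with the product of $T'$ and the local resolution used in
  \eqref{p-rat}. By \eqref{t-CR}, the cone of $\sO_X\to\mathbf Rg_*\sO_Y$ has finite
  support. As $Y$ is rational, this cone is zero, exactly as in \eqref{p-rat}. The claim
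  now follows from \eqref{t-S}.

  For the first assertion take $T=\P^{n-4}$. The Fano variety $X\times T$ is globally
  $F$-regular, because it has a section ring that is a direct summand of a polynomial ring
  over $B$.

  For the second, let $D$ be a klt del Pezzo surface over $k$ that is not globally
  $F$-split. Such a surface exists in every positive characteristic \cite{CTW18}, and it
  is rational \cite[\S3]{Tan15}. Take $T=D\times\P^{n-6}$. Then $-K_{X\times T}$ is ample.
  The variety $X\times T$ is not globally $F$-split, since a splitting would push forward
  to $D$. Finally, let $h:D'\to D$ be the minimal resolution and write
  $K_{D'}+\Delta=h^*K_D$. The divisor $\Delta$ has simple normal crossing support and
  coefficients in $[0,1)$. So $X\times D'\times\P^{n-6}$, with the pullback of $\Delta$, is
  locally a strongly $F$-regular pair, and hence klt \cite[Theorem 3.3]{HW02}. This pair
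  is crepant over $X\times T$, so $X\times T$ is klt.
\end{proof}

\end{document}
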